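\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mes}{\operatorname{mes}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}\newcommand{\II}{\mathcal I}
\numberwithin{equation}{section}
\title{Non-perturbative Anderson localization for skew-shift Schr\"odinger operators at every Diophantine frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
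We consider the operators
\[
[H\psi]_k=\psi_{k+1}+\psi_{k-1}
+v\Bigl(x+ky_1+\dots+\tbinom{k}{d-1}y_{d-1}+\tbinom kd\omega\Bigr)\psi_k,
\qquad k\in\Z,
\]
generated by the skew-shift on $\T^d$, $d\geq2$. Let $v$ be a nonconstant trigonometric polynomial and let $\omega$ be any Diophantine number. For every choice of $x,y_2,\dots,y_{d-1}$ and almost every $y_1$, we prove that $H$ has pure point spectral type wherever the Lyapunov exponent is positive, and that the eigenvectors decay exactly at the Lyapunov rate. For $v=2\lambda\cos2\pi x$ this gives localization on the whole spectrum when $|\lambda|>1$, and it reduces the conjectured localization at smaller coupling to positivity of the exponent. For a general nonconstant analytic potential, localization holds above a coupling threshold that depends on neither $\omega$ nor $d$. The proof treats $y_1$ as a second frequency and excludes double resonances on each slice of prescribed $\omega$, following an idea of Dong, Liu, You and Yuan. This requires a large deviation theorem in $x$ that is uniform in $y$. We prove it without a smallness assumption, by continuation from a complex line on which the cocycle is uniformly hyperbolic.
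\end{abstract}

\section{Introduction}
Potentials sampled along a skew-shift are deterministic, but they are expected to localize waves as random potentials do. Their theory is much less developed than that of potentials sampled along a rotation. For a rotation, positivity of the Lyapunov exponent implies localization for almost every frequency \cite{BG00}. At a given Diophantine frequency, localization is known for the almost Mathieu operator \cite{Jit99} and for large analytic potentials \cite{CSZ26}; see also \cite{Eli97,LWYZ26}. This paper proves a theorem for the skew-shift in which the frequency is given and positivity of the exponent is the only condition on the coupling.

Let $\T=\R/\Z$ and $d\geq2$. The skew-shift of $\T^d=\T_x\times\T^{d-1}_y$ is
\[
T(x,y_1,\dots,y_{d-1})=(x+y_1,\ y_1+y_2,\ \dots,\ y_{d-2}+y_{d-1},\ y_{d-1}+\omega).
\]
For $d=2$ it reads $T(x,y)=(x+y,y+\omega)$. The first coordinate of $T^k(x,y)$ is $x+P_y(k)$, where
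\[
P_y(k)=\sum_{j=1}^{d-1}\binom kj y_j+\binom kd\omega .
\]
For a real analytic, $1$-periodic function $v$ we study
\begin{equation}\label{op}
[H_{x,y}\psi]_k=\psi_{k+1}+\psi_{k-1}+v(x+P_y(k))\psi_k
\end{equation}
on $\ell^2(\Z)$, and we write $L(E)$ for its Lyapunov exponent. The frequency $\omega$ is Diophantine throughout: for some $c_0>0$ and $A\geq1$,
\begin{equation}\label{dc}
\|q\omega\|_\T\geq c_0|q|^{-A},\qquad q\in\Z\setminus\{0\}.
\end{equation}

The basic example is $d=2$ and $v=2\lambda\cos2\pi x$. It is conjectured that $L>0$ and that Anderson localization holds for every $\lambda\neq0$; see \cite[Chapter~15]{Bou05}. Herman's argument \cite{Her83} gives $L\geq\log|\lambda|$, so positivity is known for $|\lambda|>1$. Bourgain, Goldstein and Schlag \cite{BGS01} proved localization for large analytic potentials, outside a set of $(\omega,x,y)$ of small measure. Further results at large coupling appear in \cite{Bou05,Kle14,Tao17,WPP26}. At small coupling, Bourgain \cite{Bou02} found point spectrum for a set of frequencies of positive measure. For the tangent potential, localization was proved at small hopping by Shi and Yuan \cite{SY19}, and recently at all couplings, for almost every frequency and phase, by Shi and Wen \cite{SW26}.

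These results leave two questions open. First, the localization proofs vary $\omega$ and discard a set of frequencies that has no arithmetic description. They say nothing about a particular frequency, such as the golden mean. Second, the large deviation estimates for analytic potentials start from a large coupling constant. Han, Lemm and Schlag \cite{HLS20} point out that no a priori estimate of this kind is known for the skew-shift, and they assume one at an initial scale. Our main theorem answers both questions for trigonometric polynomials, in every dimension.

\begin{theorem}[Localization at a prescribed frequency]\label{main}
Let $v$ be a nonconstant real trigonometric polynomial, let $d\geq2$, and let $\omega$ satisfy \eqref{dc}. Fix arbitrary $x,y_2,\dots,y_{d-1}\in\T$. There is a set $\mathcal N\subset\T$ with $\mes\mathcal N=0$ such that the following holds for every $y_1\notin\mathcal N$. The operator $H_{x,y}$ has pure point spectral type on $\{E:L(E)>0\}$, and every eigenvector whose eigenvalue $E$ lies in this set satisfies
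\begin{equation}\label{rate}
\lim_{|k|\to\infty}\frac1{|k|}\log\bigl(|\psi_k|+|\psi_{k-1}|\bigr)=-L(E).
\end{equation}
\end{theorem}

In particular, the cosine model with $|\lambda|>1$ is localized on its whole spectrum for every Diophantine frequency, every $x$ and almost every $y$; see Corollary~\ref{cosine}. The same proof covers all nonconstant analytic potentials once the coupling is large.

\begin{theorem}[Large-coupling localization]\label{mainlarge}
Let $v$ be real analytic, $1$-periodic and nonconstant. There is $\lambda_0=\lambda_0(v)$ with the following property. Let $|\lambda|>\lambda_0$, let $d\geq2$, let $\omega$ satisfy \eqref{dc}, and fix $x,y_2,\dots,y_{d-1}\in\T$. For almost every $y_1$, the operator \eqref{op} with potential $\lambda v$ has pure point spectrum, and all its eigenvectors satisfy \eqref{rate} with $L(E)\geq\frac12\log|\lambda|>0$.
\end{theorem}

\begin{remark}[Scope]
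We do not prove that $L>0$ for the cosine with $|\lambda|\leq1$. Theorem~\ref{main} shows that this is the only missing part of the localization conjecture at Diophantine frequencies. For analytic $v$ that are not trigonometric polynomials, the method needs condition \eqref{adm} below, which may fail at small coupling.
\end{remark}

The proof has three main ingredients.

\paragraph{The linear phase as a second frequency.}
Dong, Liu, You and Yuan \cite{DLYY26} proved localization for a two-frequency weighted operator with one frequency prescribed. Their scheme has two parts: a large deviation estimate on every section of the phase space, and an avoidance estimate that varies only the other frequency. The skew-shift has just one frequency, but the same geometry is present. Put $t=y_1$, and let $(x_k,w_k)$ be the orbit of the point obtained by setting $y_1=0$. Then
\begin{equation}\label{orbit}
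T^k(x,t,y_2,\dots,y_{d-1})=(x_k+kt,\ w_k+te_1),
\end{equation}
where $e_1=(1,0,\dots,0)$. As $t$ varies, the first coordinate runs along a line of slope $k$. The prescribed orbit $w_k$ selects the section in which this line lies.

\paragraph{Uniform section estimates by continuation.}
The scheme requires a large deviation theorem in $x$ for \emph{every} $y$. An estimate on $\T^d$ would not exclude eigenvalues that are almost independent of $x$. As in \cite{Her83,SS91,Avi15}, we complexify $x$. On a suitable line $\operatorname{Im}x=\eta$ the cocycle is uniformly hyperbolic, and the estimate is elementary there. We then move this line to the real axis.

Suppose that a line is under control at all scales beyond $2^J$. Cartan's lemma shows that on a line at distance $\eps$ the exceptional sets have measure $O(e^{-c/\eps})$, at every large scale. This is polynomially small in $J$ when $\eps\asymp1/\log J$. The avalanche principle \cite{GS01} and equidistribution then bring the new line under control beyond the scale $2^{CJ}$. The successive steps have lengths of order $1,\frac12,\frac13,\dots$, so finitely many of them reach the real axis. The use of Cartan's lemma is a variant of the splitting lemma of \cite{BGS01}. Applying the avalanche principle with exceptional sets that do not shrink with the scale goes back to \cite{BJ02}. To our knowledge the continuation argument is new.

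\paragraph{Resonance exclusion.}
A single position $k\asymp R$ can exclude a set of $t$ of measure about $R^{-1}$, and these bounds cannot simply be summed. The idea of \cite[Section~4.2]{DLYY26}, which builds on \cite{BK19}, is that such a loss occurs only when the section contains a long segment of slope $k$. This is a semi-algebraic condition of small measure on $(k/R,w_k)$, so it holds for few $k$. Lemma~\ref{avoid} adapts that argument to skew-shift orbits. Our resonant sets are neighborhoods of sets with finite fibers, which lets us replace the Kakeya and transversality estimates of \cite{DLYY26} by elementary counts. The passage from avoidance to decay follows \cite{BG00}.

\medskip
Section~2 fixes notation and proves the equidistribution estimates. Section~3 contains the large deviation theorem. Section~4 proves the avoidance estimate and the two theorems, and Section~5 specializes them to cosine potentials.

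\section{Preliminaries and an equidistribution estimate}

\subsection{Notation and conventions}
\begin{itemize}
\item The potential $v$ is $1$-periodic, real on $\R$, and bounded and holomorphic on $|\operatorname{Im}z|<3h$. The spectrum lies in $\II=[-2-\|v\|_\T,2+\|v\|_\T]$, where $\|v\|_\T=\max_\T|v|$. We write $\II_1=\II+[-1,1]$.
\item We call $v$ \emph{admissible} if for every $E\in\II$ there is $\eta_E\in[0,h]$ such that
\begin{equation}\label{adm}
|v(x+i\eta_E)-E|\geq3\qquad\text{for all }x\in\R.
\end{equation}
A nonconstant real trigonometric polynomial is admissible, with $\eta_E=h$ and $h$ large.
\item The letters $C,c$ denote positive constants that may change from line to line. They depend on $v,h,d,c_0,A$, and in Section~3 also on a parameter $\gamma$. They never depend on the energy, the phase or the scale.
\item Lebesgue measure is denoted by $\mes$. In semi-algebraic descriptions, points of $\T$ are represented in $[0,1)$.
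\item We write $T^k(z,y)=(z+P_y(k),S^ky)$, also for complex $z$. Here $S$ is the measure-preserving map that $T$ induces on $\T^{d-1}$.
\end{itemize}

The transfer matrices and their normalized logarithms are
\[
M_n(z,y,E)=\prod_{k=n-1}^{0}
\begin{pmatrix}E-v(z+P_y(k))&-1\\1&0\end{pmatrix},
\qquad u_n=\frac1n\log\|M_n\|.
\]
We usually omit $E\in\II$. Put
\[
a_n(\eta,y)=\int_\T u_n(x+i\eta,y)\,dx,\qquad
L_n(\eta)=\int_{\T^{d-1}}a_n(\eta,y)\,dy,
\]
so that $L(E)=\lim_nL_n(0)=\inf_nL_n(0)$. The function $u_n$ is subharmonic and periodic in $z$, and $0\leq u_n\leq C$. Hence $L_n$ is convex and uniformly bounded on $(-3h,3h)$. It is even because $v$ and $E$ are real. Therefore
\begin{equation}\label{convex}
L_n(\eta)\geq L(E),\qquad |L_n(\eta)-L_n(\eta')|\leq C|\eta-\eta'|
\qquad(|\eta|,|\eta'|\leq2h).
\end{equation}

A semi-algebraic set has degree at most $B\geq2$ if it is a Boolean combination of $s$ polynomial inequalities of degree at most $D$, with $sD\leq B$. We use three standard facts; see \cite{BPR96}, \cite[Chapter~9]{Bou05} and, for (c), \cite{Won93}.

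\begin{lemma}\label{sa}
Let the number of variables be fixed.
\begin{enumerate}[label=$(\mathrm{\alph*})$]
\item A set defined from sets of degree at most $B$ by a fixed first-order formula has degree at most $B^C$. The bound does not depend on the coefficients.
\item A set of degree at most $B$ has at most $B^C$ connected components.
\item If $X\subset[0,1]^m$ has degree at most $B$, then $\partial X$ meets at most $B^CM^{m-1}$ cubes of the grid of mesh $1/M$.
\end{enumerate}
\end{lemma}

We also need polynomial approximations. Let $\Lambda\geq2$. Truncate the Fourier series of $v$ at order $C\Lambda$, and replace each exponential by its Taylor polynomial of degree $C\Lambda^2$. This gives a real polynomial $v_\Lambda$ of degree at most $C\Lambda^2$ such that
\begin{equation}\label{approx}
|v(z)-v_\Lambda(z)|\leq e^{-\Lambda}
\qquad(|\operatorname{Re}z|\leq\Lambda,\ |\operatorname{Im}z|\leq2h).
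\end{equation}
Taking $\Lambda=Cn^d$, we obtain for each $n\geq2$ and $|\eta|\leq2h$ a real polynomial $F_{n,\eta}(x,y,E)$ of degree at most $n^C$ with
\begin{equation}\label{poly}
\bigl|F_{n,\eta}(x,y,E)-\|M_n(x+i\eta,y,E)\|_{\rm HS}^2\bigr|\leq1
\quad\text{on }[0,1]\times[0,2]^{d-1}\times\II_1 .
\end{equation}
Here $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.

\subsection{Equidistribution along every orbit}
The next lemma is a skew-shift version of the counting estimate with a slow coordinate in \cite{DLYY26}.

\begin{lemma}[Orbit counting]\label{count}
There is $\sigma\in(0,1)$ with the following property. If $X\subset[0,1]^{1+d}$ is semi-algebraic of degree at most $B$, then for all $p\in\T^d$ and all integers $R\geq1$,
\[
\bigl|\#\{0\leq k<R:(k/R,T^kp)\in X\}-R\mes X\bigr|\leq B^CR^{1-\sigma}.
\]
\end{lemma}
\begin{proof}
Let $m=(m_0,\dots,m_{d-1})\in\Z^d\setminus\{0\}$, and let $m_j$ be its first nonzero entry. Modulo one, $m\cdot T^kp$ is a polynomial in $k$ of degree $r=d-j$ with leading coefficient $\beta=m_j\omega/r!$. By \eqref{dc}, $\|q\beta\|_\T\geq c(q|m|)^{-A}$ for $q\geq1$. We claim that, for some $\sigma_1>0$,
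\begin{equation}\label{weyl}
\Bigl|\sum_{k=0}^{R-1}e^{2\pi i\,m\cdot T^kp}\Bigr|\leq C|m|^AR^{1-\sigma_1}.
\end{equation}
For $r=1$ the sum is geometric. For $r\geq2$, choose a reduced fraction $a/q$ with $q\leq R$ and $|q\beta-a|\leq1/R$. Then $q\geq cR^{1/A}/|m|$. Weyl's inequality \cite[Lemma~2.4]{Vau97} bounds the sum by
$C_\eps R^{1+\eps}(q^{-1}+R^{-1}+qR^{-r})^{2^{1-r}}$ for every $\eps>0$, and \eqref{weyl} follows.

By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem~1.21]{DT97}, there is $\sigma_2>0$ such that any $R'$ consecutive points of an orbit visit a box $Q\subset\T^d$ exactly $R'\mes Q+O(R'^{1-\sigma_2})$ times. Divide $[0,1)^{1+d}$ into cubes of side $1/M$. The integers $k$ for which $k/R$ lies in a given side form an interval of length $R/M+O(1)$. Each cube therefore contains $RM^{-1-d}+O(R^{1-\sigma_2})$ of the points $(k/R,T^kp)$. By Lemma~\ref{sa}(c), the error in the lemma is at most
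$B^CR/M+CM^{1+d}R^{1-\sigma_2}$. Take $M=\lceil R^{\sigma_2/(d+2)}\rceil$.
\end{proof}

\begin{lemma}[Averages and upper bounds]\label{birk}
There is an integer $K\geq2$ such that, for $m\geq2$, $N\geq m^K$, $|\eta|\leq2h$ and all $(x,y)\in\T^d$,
\begin{align}
\Bigl|\frac1N\sum_{k=0}^{N-1}u_m(T^k(x+i\eta,y))-L_m(\eta)\Bigr|&\leq\frac Cm,\label{avg}\\
u_N(x+i\eta,y)&\leq L_m(\eta)+\frac Cm.\label{upper}
\end{align}
\end{lemma}
\begin{proof}
Since $\|M_m\|_{\rm HS}^2\geq2$, \eqref{poly} shows that $f=\frac1{2m}\log F_{m,\eta}$ satisfies $0\leq f\leq C$ and differs from $u_m$ by at most $C/m$. The sets $\{f>s\}$ are semi-algebraic of degree at most $m^C$. Apply Lemma~\ref{count} to them and integrate in $s$. The left side of \eqref{avg} is then at most $C/m+m^CN^{-\sigma}$, which proves \eqref{avg} for large $K$.

For each $0\leq r<m$, split $M_N$ into blocks of length $m$ starting at the sites $k\equiv r\pmod m$. The two remaining pieces contribute at most $Cm$ to $\log\|M_N\|$. Averaging over $r$ gives
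$u_N\leq N^{-1}\sum_{k<N}u_m\circ T^k+Cm/N$, and \eqref{upper} follows.
\end{proof}

\section{A large deviation theorem for the transfer matrices}
In Sections~3.1--3.3 the potential is admissible, $\gamma>0$ is fixed, and $E\in\II$ satisfies $L(E)\geq\gamma$. For $G,G'\in SL(2,\C)$ put
\[
\Delta(G',G)=\log\|G'\|+\log\|G\|-\log\|G'G\|\geq0.
\]
The induction controls the mean value of this defect on the worst section. For $N=2^j$, define
\begin{equation}\label{kappa}
\begin{split}
\kappa_j(\eta)
&=\sup_y\frac1N\int_\T\Delta\bigl(M_N(T^N(x+i\eta,y)),M_N(x+i\eta,y)\bigr)\,dx\\
&=\sup_y\bigl[a_N(\eta,y)+a_N(\eta,S^Ny)-2a_{2N}(\eta,y)\bigr].
\end{split}
\end{equation}
Clearly $0\leq\kappa_j(\eta)\leq C$.

\subsection{Initial step}
\begin{lemma}[Initial line]\label{initial}
We have $\kappa_j(\eta_E)\leq2^{1-j}$ for all $j\geq1$.
\end{lemma}
\begin{proof}
Fix $z=x+i\eta_E$ and $y$. Let $f_I$ be the determinant of the restriction of $E-H_{z,y}$ to an integer interval $I$, with $f_\emptyset=1$. By the three-term recurrence and \eqref{adm}, adding one site at either end of $I$ multiplies $|f_I|$ by at least $2$. Up to sign, the entries of $M_N$ are $f_{[0,N-1]}$, $f_{[1,N-1]}$, $f_{[0,N-2]}$ and $f_{[1,N-2]}$. Hence
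$|f_{[0,N-1]}|\leq\|M_N\|\leq2|f_{[0,N-1]}|$. Moreover,
\[
|f_{[0,2N-1]}|=\bigl|f_{[0,N-1]}f_{[N,2N-1]}-f_{[0,N-2]}f_{[N+1,2N-1]}\bigr|
\geq\tfrac34|f_{[0,N-1]}||f_{[N,2N-1]}|.
\]
The integrand in \eqref{kappa} is therefore at most $\log(16/3)<2$.
\end{proof}

\subsection{Preparations}
We quote two results, whose constants are absolute. The second is the avalanche principle for four matrices.

\begin{proposition}[Cartan estimate, {\cite[Lecture~11]{Lev96}}]\label{cartan}
Let $f$ be holomorphic on $|z-z_0|\leq6r$, with $f(z_0)\neq0$ and $\log|f|\leq\log|f(z_0)|+M$ there, where $M>0$. For every $s>0$, the set
\[
\{z:|z-z_0|\leq r,\ \log|f(z)|<\log|f(z_0)|-s\}
\]
can be covered by disks whose radii sum to at most $Cre^{-s/M}$.
\end{proposition}

\begin{proposition}[{\cite{GS01}, \cite[Proposition~3.3]{GS08}}]\label{ap}
Let $G_1,\dots,G_4\in SL(2,\C)$ and $\mu>4$. Suppose that $\|G_r\|\geq\mu$ for $1\leq r\leq4$ and $\Delta(G_{r+1},G_r)<\frac12\log\mu$ for $1\leq r\leq3$. Then
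\[
|\Delta(G_4G_3,G_2G_1)-\Delta(G_3,G_2)|\leq C/\mu .
\]
\end{proposition}

For $j\geq K$, write
\[
j_*=\lfloor j/K\rfloor,\qquad
b_j(\eta)=2^{-j_*}+\sum_{l=j_*}^{j}\kappa_l(\eta).
\]
A bound on $b_j$ along one line gives a tail estimate on all nearby lines. It is essential that the exponent in \eqref{tail} is linear in $1/\eps$.

\begin{lemma}[Nearby lines]\label{near}
Let $j\geq K$, $m=2^{j_*}$, $\eta\in[0,h]$ and $0<\eps\leq\min(1,h/12)$. Suppose that $b_j(\eta)\leq\eps^2$. Then, for $N\in\{2^j,2^{j+1}\}$, $|\eta'-\eta|\leq\eps$, every $y$ and every $s>0$,
\begin{align}
\sup_xu_N(x+i\eta',y)&\leq L_m(\eta)+C\eps,\label{nearupper}\\
\mes\{x\in\T:u_N(x+i\eta',y)<L_m(\eta)-s\}&\leq Ce^{-cs/\eps}.\label{tail}
\end{align}
\end{lemma}
\begin{proof}
Note that $N\geq m^K$ and $1/m\leq\eps^2$. By \eqref{upper} and \eqref{convex},
\begin{equation}\label{two}
u_N(z,y)\leq L_m(\eta)+
\begin{cases}
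C\eps^2,&\operatorname{Im}z=\eta,\\
C\eps,&|\operatorname{Im}z-\eta|\leq12\eps.
\end{cases}
\end{equation}
This proves \eqref{nearupper}.

Next we bound $a_N(\eta,y)$ from below. Using \eqref{kappa} at each dyadic scale between $m$ and $N/2$, we get
\[
a_N(\eta,y)\geq\frac mN\sum_{q=0}^{N/m-1}a_m(\eta,S^{qm}y)-b_j(\eta).
\]
Apply this at $S^ry$ for $0\leq r<m$, and average over $r$. The identity
$M_N\circ T^r=(M_r\circ T^N)M_NM_r^{-1}$ shows that $|a_N(\eta,S^ry)-a_N(\eta,y)|\leq Cm/N$. Together with \eqref{avg}, integrated in $x$, this gives
\begin{equation}\label{lower}
a_N(\eta,y)\geq\frac1N\sum_{k=0}^{N-1}a_m(\eta,S^ky)-C\eps^2\geq L_m(\eta)-C\eps^2 .
\end{equation}

Cover $\T$ by $\lceil1/\eps\rceil$ intervals of length $\eps$, and let $I$ be one of them. By \eqref{two} and \eqref{lower}, the function $L_m(\eta)+C\eps^2-u_N(\cdot+i\eta,y)$ is nonnegative and has integral $O(\eps^2)$ over $\T$. So there is $z_0\in I+i\eta$ with
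\[
u_N(z_0,y)\geq L_m(\eta)-C\eps .
\]
Choose unit vectors $a,a'$ for which $f(z)=\langle M_N(z,y)a,a'\rangle$ satisfies $|f(z_0)|=\|M_N(z_0,y)\|$. We have $\log|f|\leq Nu_N$. By \eqref{two}, Proposition~\ref{cartan} applies with $r=2\eps$ and $M=CN\eps$. Since $I+i\eta'$ lies within $2\eps$ of $z_0$, the part of the set in \eqref{tail} that lies in $I$ has measure at most $C\eps e^{-cs/\eps}$. Summing over $I$ proves \eqref{tail}.
\end{proof}

\subsection{Inductive step}
\begin{lemma}[Doubling the scale]\label{double}
There are $\eps_0,c_1>0$ and $j_0\geq K$ with the following property. If $j\geq j_0$, $0<\eps\leq\eps_0$, $\eta\in[0,h]$ and $b_j(\eta)\leq\eps^2$, then
\begin{equation}\label{rec}
\kappa_{j+1}(\eta')\leq\tfrac12\kappa_j(\eta')+2^{-j}+Ce^{-c_1/\eps}
\qquad\text{whenever }|\eta'-\eta|\leq\eps .
\end{equation}
\end{lemma}
\begin{proof}
Let $N=2^j$, $m=2^{j_*}$ and $\bar L=L_m(\eta)$. By \eqref{convex}, $\bar L\geq\gamma$. Fix $y$ and put
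\[
G_r=M_N\bigl(T^{(r-1)N}(x+i\eta',y)\bigr),\qquad 1\leq r\leq4.
\]
If $\eps_0$ is small, \eqref{nearupper} gives $\log\|G_r\|\leq N(\bar L+\gamma/20)$. The estimate \eqref{tail} holds on every section, and $T$ acts on $x$ by translations. Thus, outside a set of $x$ of measure at most $Ce^{-c_1/\eps}$, all seven inequalities
\[
\log\|G_r\|\geq N(\bar L-\gamma/20),\qquad
\log\|G_{r+1}G_r\|\geq2N(\bar L-\gamma/20)
\]
hold. For these $x$ we have $\Delta(G_{r+1},G_r)\leq\gamma N/5$. Proposition~\ref{ap}, with $\mu=e^{9\gamma N/10}$ and $j_0$ large, gives
\[
\Delta(G_4G_3,G_2G_1)\leq\Delta(G_3,G_2)+1 .
\]
For the other $x$ the left side is at most $CN$. Since $\Delta\geq0$, it follows that
\[
\int_\T\Delta(G_4G_3,G_2G_1)\,dx\leq N\kappa_j(\eta')+1+CNe^{-c_1/\eps}.
\]
Divide by $2N$ and take the supremum over $y$.
\end{proof}

Call $\eta\in[0,h]$ \emph{$J$-regular} if $\kappa_j(\eta)\leq j^{-5}$ for all $j\geq J$. From the definition of $b_j$,
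\begin{equation}\label{bj}
j\geq KJ\ \text{ and }\ \kappa_l(\eta)\leq l^{-5}\ \ (J\leq l\leq j)
\quad\Longrightarrow\quad b_j(\eta)\leq Cj^{-4}.
\end{equation}

\begin{lemma}[Moving the line]\label{move}
There are $J_0$ and $c_2>0$ with the following property. If $J\geq J_0$ and $\eta$ is $J$-regular, then every $\eta'\in[0,h]$ with $|\eta'-\eta|\leq c_2/\log J$ is $2KJ$-regular.
\end{lemma}
\begin{proof}
Put $c_2=c_1/6$, $\eps=c_2/\log J$ and $J'=2KJ$. We take $J_0$ large throughout.

We first use the line $\eta$. By \eqref{bj}, $b_j(\eta)\leq\eps^2$ for all $j\geq KJ$. Since $e^{-c_1/\eps}=J^{-6}$, Lemma~\ref{double} gives
\[
\kappa_{j+1}(\eta')\leq\tfrac12\kappa_j(\eta')+CJ^{-6}\qquad(j\geq KJ).
\]
Starting from $\kappa_{KJ}(\eta')\leq C$, we find $\kappa_j(\eta')\leq CJ^{-6}$ for all $j\geq J'$. In particular,
\[
\kappa_j(\eta')\leq j^{-5}\qquad(J'\leq j\leq KJ').
\]

From here on we use only the line $\eta'$. Let $j\geq KJ'$, and suppose that $\kappa_l(\eta')\leq l^{-5}$ for $J'\leq l\leq j$. By \eqref{bj}, $b_j(\eta')\leq j^{-2}$. Apply Lemma~\ref{double} with both lines equal to $\eta'$ and with $\eps=1/j$. This gives
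\[
\kappa_{j+1}(\eta')\leq\tfrac12j^{-5}+2^{-j}+Ce^{-c_1j}\leq(j+1)^{-5},
\]
and the induction is complete.
\end{proof}

\begin{proposition}[Large deviations on every section]\label{ldt}
Let $v$ be admissible and let $\omega$ satisfy \eqref{dc}. There is $\tau>0$, and for each $\gamma>0$ there is $N_0$, such that the following holds. If $E\in\II$, $L(E)\geq\gamma$ and $N\geq N_0$, then for every $y\in\T^{d-1}$,
\begin{align}
\sup_{x\in\T}u_N(x,y)&\leq L(E)+N^{-\tau},\label{ldtupper}\\
\mes\{x\in\T:u_N(x,y)<L(E)-N^{-\tau}\}&<e^{-N^\tau}.\label{ldtlower}
\end{align}
\end{proposition}
\begin{proof}
\emph{Step 1: reaching the real axis.}
By Lemma~\ref{initial}, $\eta_E$ is $J_0$-regular, after increasing $J_0$ if necessary. Applying Lemma~\ref{move} $q$ times shows that every point of $[0,h]$ within distance
\[
\sum_{r=0}^{q-1}\frac{c_2}{\log J_0+r\log(2K)}
\]
of $\eta_E$ is $(2K)^qJ_0$-regular. The series diverges, so this distance exceeds $h$ for some $q$ that does not depend on $E$. Thus $0$ is $J_1$-regular, with $J_1$ independent of $E$.

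\emph{Step 2: the rate of convergence.}
By \eqref{bj}, $b_j(0)\leq j^{-3}$ for large $j$. Lemma~\ref{double} with $\eps=j^{-3/2}$ gives $\kappa_{j+1}(0)\leq\frac12\kappa_j(0)+C2^{-j}$. Hence $\kappa_j(0)\leq Cj2^{-j}$. Integrating \eqref{kappa} in $y$ and summing, we obtain
\begin{equation}\label{speed}
L_{2^j}(0)-L(E)\leq Cj2^{-j},\qquad b_j(0)\leq Cj2^{-j/K}.
\end{equation}

\emph{Step 3: the two estimates.}
Put $\tau_1=1/(7K)$. Given a large $N$, apply \eqref{upper} with the power of two $m$ for which $m^K\leq N<(2m)^K$. By \eqref{speed}, this proves \eqref{ldtupper} with exponent $\tau_1$.

If $N=2^j$ is large, then \eqref{speed} allows us to apply Lemma~\ref{near} with $\eps=N^{-1/(3K)}$ and $s=N^{-\tau_1}$. Since $L_m(0)\geq L(E)$ and $s/\eps=N^{4/(21K)}$, we get \eqref{ldtlower} with exponent $\tau_1$.

For general $N$, choose a power of two $N'\in[2N,4N)$. Then
\[
Nu_N\geq N'u_{N'}-(N'-N)\,u_{N'-N}\circ T^N\geq NL(E)-7N^{1-\tau_1}
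\]
outside a set of $x$ of measure less than $e^{-N^{\tau_1}}$. The proposition follows with $\tau=\tau_1/2$.
\end{proof}

\subsection{Large coupling}
The following is the argument of Sorets and Spencer \cite{SS91}.

\begin{lemma}\label{large}
Let $v$ be nonconstant. There is $\lambda_0(v)>1$ such that, for $|\lambda|>\lambda_0$, the potential $\lambda v$ is admissible and its Lyapunov exponent is at least $\frac12\log|\lambda|$ on the corresponding interval $\II$.
\end{lemma}
\begin{proof}
For each real $s$, the function $v-s$ has finitely many zeros modulo one in the strip $0\leq\operatorname{Im}z\leq h$. So it has no zero on some horizontal line in that strip. For $|s|\geq\|v\|_\T+1$ we may use the real axis. By compactness in the remaining $s$, there is $\eps_1=\eps_1(v)>0$ such that $|v-s|\geq\eps_1$ on the chosen line for every $s$. Taking $s=E/\lambda$ gives \eqref{adm} when $|\lambda|\eps_1\geq3$.

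The recurrence used in Lemma~\ref{initial} also gives $L_n(\eta_E)\geq\log(|\lambda|\eps_1-1)$. Trivially $L_n(2h)\leq\log|\lambda|+C(v)$. Since $L_n$ is even and convex,
\[
L_n(\eta_E)\leq L_n(h)\leq\tfrac12L_n(0)+\tfrac12L_n(2h).
\]
Therefore $L_n(0)\geq\log|\lambda|-C(v)$ for all $n$.
\end{proof}

\section{Exponential decay of generalized eigenvectors}

\subsection{Preparations}
Let $p\in\T^d$, and let $\psi$ be a real solution of $H_p\psi=E\psi$. Put $\Psi_k=(\psi_k,\psi_{k-1})^{\mathsf T}$, so that $\Psi_{k+n}=M_n(T^kp)\Psi_k$. The next inequality takes the place of the Poisson formula.

\begin{lemma}\label{three}
For all $k\in\Z$ and $n\geq1$,
\[
\|M_{2n}(T^{k-n}p)\|\,\|\Psi_k\|
\leq\|M_n(T^kp)\|\,\|\Psi_{k-n}\|+\|M_n(T^{k-n}p)\|\,\|\Psi_{k+n}\|.
\]
\end{lemma}
\begin{proof}
Write $G=M_n(T^{k-n}p)$ and $G'=M_n(T^kp)$. We may assume that $e=\Psi_k$ is a unit vector. Let $f$ be its rotation by $\pi/2$. Since $\det G=1$, we have $\|G^{\mathsf T}f\|=\|G^{-1}e\|=\|\Psi_{k-n}\|$. Now take norms in
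$G'G=(G'f)(G^{\mathsf T}f)^{\mathsf T}+(G'e)(G^{\mathsf T}e)^{\mathsf T}$.
\end{proof}

\subsection{Semi-algebraic estimates at a fixed frequency}
\begin{lemma}[Avoidance along a prescribed orbit]\label{avoid}
Let $Z\subset[0,1]_t\times[0,1]^{d-1}_w\times[0,1]_\xi$ be semi-algebraic of degree at most $B$. Suppose that every fiber $Z_{t,w}=\{\xi:(t,w,\xi)\in Z\}$ is finite. Let $(x_k,w_k)$, $k\in\Z$, be any orbit of $T$. If $R\geq2$ is an integer and $0<\delta\leq R^{-10}$, then
\begin{equation}\label{avoidbound}
\begin{split}
\mes\bigl\{t\in[0,1]:\ &\|x_k+kt-\xi\|_\T\leq\delta\text{ for some }R\leq|k|<2R\\
&\text{and some }\xi\in Z_{t,w_k}\bigr\}\leq B^CR^{-\sigma}.
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $R$ exceeds a large fixed power of $B$, since otherwise the bound is trivial. We treat the integers $k_0\leq k<k_0+R$, where $k_0=R$ or $k_0=1-2R$.

By Lemma~\ref{sa}(b), each fiber has at most $B^C$ points. Hence the planar set
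\[
\Gamma_w=\{(t,\xi):0\leq t\leq1,\ \dist(\xi,Z_{t,w})\leq\delta\}\subset[0,1]\times[-1,2]
\]
has area at most $B^C\delta$. A parameter $t$ is excluded at position $k$ exactly when one of the lines
\[
\mathcal L_{k,q}:\quad\xi=x_k+kt-q,\qquad q\in\Z,
\]
meets $\Gamma_{w_k}$ above $t$. Only $O(R)$ values of $q$ can occur. Put $\ell=R^{-3}$, and call a closed segment \emph{long} if its projection to the $t$-axis has length $\ell$.

\emph{Step 1: slopes of long segments.}
Define
\[
\mathfrak D=\{(s,w)\in[0,1]^d:\Gamma_w\text{ contains a long segment of slope }k_0+Rs\}.
\]
By Lemma~\ref{sa}(a), this set has degree at most $B^C$. Fix $w$. The projection of a long segment in $\Gamma_w$ contains two consecutive points $t',t''$ of $(\ell/2)\Z$. Its slope is thus within $4\delta/\ell$ of a number
\[
\frac{\xi''-\xi'}{t''-t'},\qquad \xi'\in Z_{t',w},\quad\xi''\in Z_{t'',w}.
\]
There are at most $B^C/\ell$ such numbers. Integrating in $w$, we get
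$\mes\mathfrak D\leq B^C\delta\ell^{-2}\leq B^CR^{-4}$.

\emph{Step 2: few positions carry a long segment.}
Let $\mathcal J$ be the set of $k$ for which $\Gamma_{w_k}$ contains a long segment of slope $k$. This means that $((k-k_0)/R,w_k)\in\mathfrak D$. Apply Lemma~\ref{count} to $\{(s,x,w):(s,w)\in\mathfrak D\}$ and the point $(x_{k_0},w_{k_0})$. It gives
\begin{equation}\label{few}
\#\mathcal J\leq B^CR^{1-\sigma}.
\end{equation}

\emph{Step 3: short intersections.}
Each set $\mathcal L_{k,q}\cap\Gamma_{w_k}$ has at most $B^C$ components. Consider those whose projections have length at most $\ell$. Summed over all $k$ and $q$, they exclude a set of $t$ of measure at most $B^CR^2\ell=B^CR^{-1}$. Every point of any other component lies on a long segment of slope $k$ in $\Gamma_{w_k}$, and then $k\in\mathcal J$.

\emph{Step 4: long intersections.}
Fix $k\in\mathcal J$, and let $\Gamma'$ be the union of all long segments of slope $k$ in $\Gamma_{w_k}$. It is semi-algebraic of degree at most $B^C$. Suppose that $\Gamma'$ contains a horizontal segment of length $\varrho$. Through each of its points passes a segment of slope $k$ and height $|k|\ell$ that lies in $\Gamma_{w_k}$. By Fubini's theorem, $\varrho|k|\ell\leq B^C\delta$. Hence $\varrho|k|\leq B^CR^{-7}<1$.

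The lines $\mathcal L_{k,q}$ cross a horizontal line at points spaced $1/|k|$ apart. So each component of a horizontal section of $\Gamma'$ contains at most one crossing, and each section contains at most $B^C$ crossings. Parametrize the lines by the height $\xi\in[-1,2]$, with $|dt|=d\xi/|k|$. This gives
\[
\sum_q\mes\{t:(t,x_k+kt-q)\in\Gamma'\}\leq3B^C/R .
\]
Sum over $k\in\mathcal J$ using \eqref{few}, and add the contribution of Step~3.
\end{proof}

\subsection{Decay at a fixed frequency}
\begin{theorem}[Exponential decay]\label{decay}
Let $v$ be admissible, let $\omega$ satisfy \eqref{dc}, and fix $x,y_2,\dots,y_{d-1}\in\T$. Write $p_t=(x,t,y_2,\dots,y_{d-1})$. There is a null set $\mathcal N\subset[0,1]$ with the following property. If $t\notin\mathcal N$, $E\in\II$ and $L(E)>0$, then every nonzero polynomially bounded solution of $H_{p_t}\psi=E\psi$ satisfies \eqref{rate}.
\end{theorem}
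\begin{proof}
Let $(x_k,w_k)=T^kp_0$, so that $T^kp_t$ is given by \eqref{orbit}.

\emph{Step 1: candidate energies and the null set.}
For an integer $n\geq2$, put
\[
N=n^2,\qquad N_1=(2N)^K,\qquad\delta_n=e^{-(\log n)^2}.
\]
By \eqref{approx}, there are real polynomials $V_k(t)$ of degree at most $n^C$ such that
\[
|V_k(t)-v(x_k+kt)|\leq e^{-N}\qquad(0\leq t\leq1,\ |k|\leq2N_1).
\]
Restrict the Schr\"odinger operator with potential $V_k(t)$ to each subinterval of $[-2N_1,2N_1]$. Let $\mathcal E_n(t)$ be the finite set of all the resulting eigenvalues that lie in $\II_1$. The relation $E'\in\mathcal E_n(t)$ is semi-algebraic in $(t,E')$, of degree at most $n^C$.

Let $F=F_{2n,0}$ be the polynomial in \eqref{poly}. For rational $g>0$, let $Z^{n,g}$ consist of those $(t,w,\xi)\in[0,1]^{d+1}$ for which there is $E'\in\mathcal E_n(t)$ such that the polynomial
\begin{equation}\label{f}
F(\,\cdot\,,w+te_1,E')-e^{4ng}
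\end{equation}
vanishes at $\xi$ but is not identically zero. All fibers $Z^{n,g}_{t,w}$ are finite. By Lemma~\ref{sa}(a), the degree of $Z^{n,g}$ is at most $n^C$.

For a large integer $D$, define
\[
\begin{split}
\mathcal R_{n,g}=\bigl\{t\in[0,1]:\ &\|x_k+kt-\xi\|_\T\leq\delta_n
\text{ for some }n^D\leq|k|\leq n^{D+2}\\
&\text{and some }\xi\in Z^{n,g}_{t,w_k}\bigr\}.
\end{split}
\]
Apply Lemma~\ref{avoid} with $R=2^rn^D\leq n^{D+2}$, $r\geq0$. Its hypothesis $\delta_n\leq R^{-10}$ holds for large $n$. Summing over $r$ gives
$\mes\mathcal R_{n,g}\leq n^{C-\sigma D}$, where $C$ does not depend on $D$. Fix $D$ so that this is at most $n^{-2}$. By the Borel--Cantelli lemma,
\[
\mathcal N=\bigcup_{g}\limsup_{n\to\infty}\mathcal R_{n,g}
\]
is a null set. Its definition involves neither $E$ nor $\psi$.

\emph{Step 2: the energy is close to a candidate.}
Let $t,E,\psi$ be as in the theorem, and write $p=p_t$ and $L=L(E)$. Taking real and imaginary parts, we may assume that $\psi$ is real. Fix $0<\eps<L/10$ and a rational $g$ with $L-2\eps<g<L-\eps$. From now on $n$ is large, depending on all these data. In particular $t\notin\mathcal R_{n,g}$.

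By \eqref{ldtupper} and Lemma~\ref{three}, for all $m\geq n$ and $k\in\Z$,
\begin{equation}\label{contract}
u_{2m}(T^{k-m}p)\geq L-2\eps\quad\Longrightarrow\quad
\|\Psi_k\|\leq2e^{-m(L-5\eps)}\max_\pm\|\Psi_{k\pm m}\| .
\end{equation}
By \eqref{avg}, the mean of $u_{2N}(T^{k-N}p)$ over any $N_1$ consecutive values of $k$ is at least $L-\eps$. We may therefore apply \eqref{contract}, with $m=N$, at some $k_+\in(N_1,2N_1]$ and at some $k_-\in[-2N_1,-N_1)$. Since $\psi$ is polynomially bounded,
$\|\Psi_{k_\pm}\|\leq e^{-NL/3}$.

The restriction of $\psi$ to $[k_-,k_+-1]$ has norm at least $\|\Psi_0\|>0$. It solves the eigenvalue equation on that interval up to the two boundary terms $\psi_{k_--1}$ and $\psi_{k_+}$. By self-adjointness, there is $E'\in\mathcal E_n(t)$ with
\begin{equation}\label{close}
|E-E'|\leq2\|\Psi_0\|^{-1}e^{-n^2L/3}+e^{-n^2}.
\end{equation}

\emph{Step 3: no second resonance.}
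We claim that
\begin{equation}\label{good}
u_{2n}(T^kp)\geq L-2\eps\qquad(n^D\leq|k|\leq n^{D+2}).
\end{equation}
Fix such a $k$. Put $y=w_k+te_1$, let $\xi_0$ be the fractional part of $x_k+kt$, and let $f$ be the polynomial \eqref{f} with $w=w_k$. The function $\|M_{2n}\|_{\rm HS}^2$ is Lipschitz in the energy with constant $e^{Cn}$. So \eqref{poly} and \eqref{close} give
\[
\bigl|f(\xi)+e^{4ng}-\|M_{2n}(\xi,y,E)\|_{\rm HS}^2\bigr|\leq2\qquad(0\leq\xi\leq1).
\]
If \eqref{good} fails at $k$, then $f(\xi_0)<0$, because $g>L-2\eps$.

On the other hand, apply \eqref{ldtlower} on the section $y$, with $\gamma=L$. It shows that $u_{2n}(\xi,y)\geq L-\eps$ outside a set of $\xi$ of measure less than $\delta_n$. At such points $f(\xi)>0$, because $g<L-\eps$. One of them lies in $[0,1]$ within $\delta_n$ of $\xi_0$. Thus $f$ is not identically zero and has a root in $[0,1]$ within $\delta_n$ of $\xi_0$. This root belongs to $Z^{n,g}_{t,w_k}$, which contradicts $t\notin\mathcal R_{n,g}$.

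\emph{Step 4: exponential decay.}
For large $|k|$, choose $n$ with $n^{D+1}\leq|k|<(n+1)^{D+1}$. By \eqref{good}, the conclusion of \eqref{contract} holds with $m=n$ at every site $k'$ with $2n^D\leq|k'|\leq2|k|$. Starting at $k$, we can iterate it $q=\lfloor(|k|-2n^D)/n\rfloor$ times. Hence
\[
\|\Psi_k\|\leq\bigl(2e^{-n(L-5\eps)}\bigr)^q\max_{|k'|\leq2|k|}\|\Psi_{k'}\|.
\]
As $|k|\to\infty$, we have $qn/|k|\to1$ and $q/|k|\to0$, and the maximum grows at most polynomially. Since $\eps$ is arbitrary,
$\limsup_{|k|\to\infty}|k|^{-1}\log\|\Psi_k\|\leq-L$.

Finally, a matrix in $SL(2,\R)$ and its inverse have the same norm. So \eqref{ldtupper} gives $\|\Psi_k\|\geq e^{-|k|(L+o(1))}\|\Psi_0\|$, and \eqref{rate} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The potential is admissible. Let $\mathcal N$ be given by Theorem~\ref{decay}, and let $y_1\notin\mathcal N$. By Schnol's theorem (see \cite{DF22}), every spectral measure of $H_{x,y}$ is carried by the energies in $\II$ that admit a nonzero polynomially bounded solution. By Theorem~\ref{decay}, each such energy with $L(E)>0$ is an eigenvalue. There are only countably many eigenvalues, so the spectral type on $\{L>0\}$ is pure point. Every eigenvector is bounded, and hence those in this region satisfy \eqref{rate}.
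\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainlarge}]
Take $\lambda_0$ from Lemma~\ref{large}. Then $\lambda v$ is admissible and $L\geq\frac12\log|\lambda|$ on $\II$. The preceding argument applies to the whole spectrum.
\end{proof}

\section{Application to cosine potentials with polynomial phase}
We restate Theorem~\ref{main} for the cosine, with the phase written as an ordinary polynomial. The case $d=2$ is the model in the conjecture recalled in the introduction.

\begin{corollary}\label{cosine}
Let $\lambda\neq0$, let $d\geq2$, and let $\alpha_d$ be Diophantine. Fix arbitrary real numbers $\alpha_0,\alpha_2,\dots,\alpha_{d-1}$, and consider
\[
[H\psi]_k=\psi_{k+1}+\psi_{k-1}
+2\lambda\cos\bigl(2\pi(\alpha_dk^d+\dots+\alpha_1k+\alpha_0)\bigr)\psi_k .
\]
For almost every $\alpha_1$, the operator $H$ has pure point spectral type on $\{L>0\}$, and its eigenvectors in this region satisfy \eqref{rate}. If $|\lambda|>1$, this holds on the whole spectrum, with $L(E)\geq\log|\lambda|$.
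\end{corollary}
\begin{proof}
Expand the polynomial in the basis $\binom kj$, $0\leq j\leq d$. The top coefficient is $\omega=d!\,\alpha_d$, which is Diophantine. The coefficient $y_1$ equals $\alpha_1$ plus a constant, and the other coefficients do not depend on $\alpha_1$. Theorem~\ref{main} gives the first assertion.

The second follows from Herman's bound \cite{Her83}, whose proof is short in our notation. The function $L_n(\eta)-2\pi\eta$ is convex on $[0,\infty)$ and tends to $\log|\lambda|$ as $\eta\to\infty$. It is therefore nonincreasing, so $L_n(0)\geq\log|\lambda|$ for every $n$.
\end{proof}

The same argument gives localization on the whole spectrum for every trigonometric polynomial whose top Fourier coefficient has modulus greater than one. For the cosine with $0<|\lambda|\leq1$, any proof that $L>0$ on a set of energies now yields localization on that set, at the same Diophantine frequency.

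\end{document}
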